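# The strong Chinburg conjecture and the range of the two-variable Mahler measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong form of Chinburg's conjecture in every weight. If χ is a real primitive Dirichlet character, n ≥ 2 and L(χ,1−n) = 0, then L′(χ,1−n) is a rational multiple of the Mahler measure of an integer polynomial in n variables. We also determine, up to rational factors, all Mahler measures of integer polynomials in two variables. They form the nonnegative half of an explicit ℚ-vector space of periods, which contains L′(A,0) for every elliptic curve A over ℚ.

## 1. Introduction

Let m(P) be the mean of log|P| over the unit torus. Smyth [S] proved that m(1+x+y) = L′(χ₋₃,−1). Chinburg [C] conjectured that, for every odd quadratic character χ and every even n ≥ 2, a nonzero rational multiple of L′(χ,1−n) is the Mahler measure of an element of ℚ(x₁,…,xₙ). This is the *weak* conjecture. The *strong* conjecture asks for an element of ℤ[x₁,…,xₙ] (see [BM, GT]).

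**Previous results.**

- In two variables the strong conjecture was known for finitely many conductors, through work of Smyth, Ray [R], Boyd and Rodriguez-Villegas [BRV] and others. See the accounts in [BM, GT].
- Lalín [L] evaluated n-variable families as combinations of values of ζ and L(χ₋₄,·) of several weights.
- Using her integrals, Guo and Tao [GT] recently proved the weak conjecture. For n = 2 they obtained a polynomial over ℚ. This leaves the strong conjecture open, because clearing denominators adds a logarithm.
- Zudilin [Z] had suggested that identities with an extra logarithm are the more plausible ones. For CM elliptic curves A over ℚ, Pengo [P] obtained identities m(P) = rL′(A,0) + log|s| with r rational and s algebraic.

**New results.**

**Theorem A.** *Let n ≥ 2 and let χ be a real primitive Dirichlet character, possibly trivial, with χ(−1) = (−1)ⁿ⁻¹. There are a nonzero P ∈ ℤ[x₁,…,xₙ] and a nonzero integer r with m(P) = rL′(χ,1−n). In particular, the strong Chinburg conjecture is true.*

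This follows from a general converse to Deninger's description [D] of Mahler measures as periods. Put
$$\mathcal M_n=\{r\,m(P): r\in\mathbb Q_{\ge0},\ 0\ne P\in\mathbb Z[x_1,\dots,x_n]\}.$$
This is an additively closed set of nonnegative numbers. Throughout, d = n−1 ≥ 1. For functions f₀,…,f_d holomorphic and nowhere zero on [0,1]ᵈ, and a branch of log f₀, put
$$I(f_0,\dots,f_d)=\operatorname{Re}\frac1{(2\pi i)^d}\int_{[0,1]^d}\log f_0\ d\log f_1\wedge\dots\wedge d\log f_d .$$
Let $\mathcal P_n$ be the ℚ-span of these numbers for $f_i\in\overline{\mathbb Q}(t_1,\dots,t_d)$. For d = 1, let $\mathcal P^{\rm alg}$ be their ℚ-span for $f_0,f_1$ algebraic over ℚ(t).

**Theorem B.** *For n ≥ 2, every nonnegative element of $\mathcal P_n$ lies in $\mathcal M_n$.*

**Theorem C.** $\mathcal M_2=\{v\in\mathcal P^{\rm alg}:v\ge0\}$.

**Corollary D.** *Each of the following numbers is a rational multiple of the Mahler measure of a polynomial in ℤ[x,y]:*

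1. *m(R), for every nonzero R ∈ ℚ(x,y);*
2. *L′(A,0), for every elliptic curve A over ℚ;*
3. *Vol(Y)/π, for every complete oriented hyperbolic 3-manifold Y of finite volume.*

We obtain no useful bounds for the degrees or the rational factors. We do not prove an analogue of Theorem C for n ≥ 3.

**Method.** The difficulty is that Mahler measures of integer polynomials can be added but not obviously subtracted. We construct polynomials whose integration chain in Jensen's formula runs many times over the same cube, with a bound for the Mahler measure that does not depend on the number of repetitions. This shows that a seminorm measuring the failure of subtraction is continuous in the functions $f_i$. Subdividing the cube then shows that the seminorm vanishes.

Two auxiliary devices also appear in [GT]: isolating one embedding by weak approximation, and controlling signs by a high power of a fixed function. The identities in §3 are analytic forms of the Steinberg and Dennis–Stein relations.

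**Conventions.** Holomorphic on a compact set means holomorphic near it. *Weak approximation* means the density of a number field F in F⊗ℝ. Let $\mathcal L$ be the ℚ-span of the numbers log|a| with $a\in\overline{\mathbb Q}^\times$. Since I(|a|, 1+(i−1)t) = ¼ log|a|, we have $\mathcal L\subset\mathcal P_2$. We write η(f,g) = log|f| d arg g − log|g| d arg f.

## 2. Logarithms

**Proposition 1.** *Every nonnegative element of $\mathcal L$ lies in $\mathcal M_2$.*

*Proof.* Let $\mathcal L_0$ be the ℚ-span of the logarithms of primes. Fix k ≥ 2, take a large integer R, and put
$$Z(t)=\frac1R\prod_{j=0}^{k-1}\frac{(1-t/R^{8j+1})(1-t/R^{8j+7})}{(1-t/R^{8j+3})(1-t/R^{8j+5})}.$$
Near $|t|=R^{8j+2}$ we have $Z\sim-t/R^{8j+2}$ and $Z(R^2t)\sim R$. Near $|t|=R^{8j+6}$ we have $Z\sim-R^{8j+6}/t$ and $Z(R^2t)\sim1/R$. As deg Z = 2k, the set |Z| = 1 consists of 2k Jordan curves, one near each of these circles.

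Let Y = Z(t)(1−ε/t)ᵏ, with ε > 0 small and rational. It has degree 3k. The set |Y| = 1 consists of perturbations of those curves and a part near 0. On the k curves $\Gamma_j$ near $|t|=R^{8j+2}$ we have |Z(R²t)| > 2, and Y winds once positively along each of them. On the rest of the set, |Z(R²t)| < 1/2.

Choose φ ∈ ℚ[t] equal to 1 at ε and to 0 at all other zeros and poles of Y. With y = Y(t), put
$$S=c(y)\operatorname{Norm}_{\mathbb Q(t)/\mathbb Q(y)}\Big(x-Z(R^2t)\big(\lambda_0+(\lambda_1-\lambda_0)\varphi(t)\big)\Big).$$
The poles of Z(R²t) and φ lie over y = 0, ∞, 1/R. So a suitable $c(y)=c_0y^a(Ry-1)^b$, with c₀ ∈ ℤ, gives S ∈ ℤ[x,y,λ₀,λ₁]. The degree of S in (λ₀,λ₁) is at most 3k.

Apply Jensen's formula in x, and let δ = δ(k) be small. If |λ₀|, |λ₁| < δ, then m(S) = m(c) ∈ $\mathcal L_0$. If |λ₀−1|, |λ₁−1| < δ, exactly the curves $\Gamma_j$ contribute, and the residue theorem gives
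$$m(S)=m(c)+c'+k\big(k\log|\lambda_1|-(k-1)\log|\lambda_0|\big).$$
Here $c'=\frac1{2\pi}\sum_j\int_{\Gamma_j}\eta(Z(R^2t),Y)$. It is a sum of logarithms of absolute values of rational tame symbols, so $c'\in\mathcal L_0$.

Now let K ⊂ ℝ be a number field. Let λ₀, λ₁ ∈ K be within δ of 1, and of modulus less than δ under all other embeddings. Let B be a positive integer with Bλ₀ and Bλ₁ integral. Taking the norm of $B^{3k}S$ to ℚ gives
$$3[K:\mathbb Q]\log B+k\log\lambda_1-(k-1)\log\lambda_0+c_{k,K}\in\mathcal M_2,\tag{1}$$
where $c_{k,K}\in\mathcal L_0$ depends only on k and K. We use (1) three times.

(i) Choose an integer q ≥ 2 such that $\log q-c_{4,\mathbb Q}$ is a nonnegative combination of logarithms of primes. Given a positive integer b, apply (1) with k = 4, λ₀ = 1, $B=b\lfloor q^\nu/b\rfloor$ and $\lambda_1=q^\nu/B$, for ν large. It follows that (4ν+1) log q − log b ∈ $\mathcal M_2$. Hence for each $\ell\in\mathcal L_0$ we have C log q − ℓ ∈ $\mathcal M_2$ for all large rational C.

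(ii) Let a > b be positive integers. Choose arbitrarily large ν, ν′ such that $\lambda_1=(a/b)^\nu q^{-\nu'}$ is within δ of 1. With λ₀ = 1 and $B=b^\nu q^{\nu'}$, (1) reads
$$k\nu\log(a/b)-\big[(k-3)\nu'\log q-3\nu\log b-c_{k,\mathbb Q}\big]\in\mathcal M_2 .$$
The ratio ν′/ν tends to a positive limit independent of k. By (i), the bracket lies in $\mathcal M_2$ if first k and then ν are large. So log(a/b) ∈ $\mathcal M_2$. Thus all positive elements of $\mathcal L_0$ lie in $\mathcal M_2$.

(iii) Let α > 1 be real algebraic and K = ℚ(α). Write α = β₁/β₀, where the $\beta_i>1$ are integers of K exceeding their moduli under all other embeddings. For example, take β₀ to be a denominator of α times a high power of a Pisot generator of K. Put
$$\lambda_0=\beta_0^{k\nu}/\lfloor\beta_0^{k\nu}\rfloor,\qquad \lambda_1=\beta_1^{(k-1)\nu}/\lfloor\beta_1^{(k-1)\nu}\rfloor .$$
Dividing (1) by k(k−1)ν gives $\mu\in\mathcal M_2$ with μ ≡ log α mod $\mathcal L_0$ and $\mu=O(1/k)+O_k(1/\nu)$. We may therefore assume μ < log α. Then log α − μ ∈ $\mathcal M_2$ by (ii), so log α ∈ $\mathcal M_2$. ∎

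## 3. Reduction to flat functions

Put
$$w(t)=t(1-t),\qquad W=\prod_{j=1}^d w(t_j),\qquad D(\rho)=\{t\in\mathbb C:|w(t)|\le\rho\}.$$
The Cassini domain D(ρ) is convex for ρ ≥ 1/2. For ρ < 1/4 it has two components, around 0 and 1.

A function is *k-flat* on a set if it equals eᵘ there, with u holomorphic and divisible by Wᵏ. We then take u as its logarithm. *Flat* means 1-flat. On flat functions I is multiplicative in each entry, and it is alternating by Stokes' theorem.

Near the origin of ℂ² we have the following congruences, modulo forms dH with H holomorphic and divisible by ab:
$$\log(1-ab)\,d\log a\equiv\log(1+b-ab)\,d\log\big((1-a)(1-ab)\big),\tag{2}$$
$$\log(1-a)\,d\log(1-b)\equiv\log(1-ab)\,d\log\frac{a(1-b)}{1-a}.\tag{3}$$
Indeed, all four forms are holomorphic and pull back to zero on both axes. Both sides of (2) have derivative da∧db/(1−ab). Both sides of (3) have derivative da∧db/((1−a)(1−b)).

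We also use the notation I when $f_1,\dots,f_d$ have zeros, provided the integrand is holomorphic.

**Lemma 2.** *Let $c,b_1,\dots,b_d$ be holomorphic and bounded by 1 on the cube, with $b_i\not\equiv0$. Let δ > 0 be small in terms of d, and put*
$$\varphi=1-(\delta W^k)^n\,c\,b_1\cdots b_d .$$
*Then $I(\varphi,b_1,\dots,b_d)$ is a sum of 2ᵈ terms $\pm I(f_0,\dots,f_d)$, where*
$$f_i=1+\delta W^k\,p_i(\delta W^k,c,b_1,\dots,b_d)$$
*and the $p_i$ belong to a finite set of integer polynomials depending only on d.*

*Proof.* Write $d\log b_i=d\log(\delta W^kb_i)-d\log(\delta W^k)$ and expand. We get terms $\pm I(\varphi,B_1,\dots,B_d)$ with $B_i\in\{\delta W^kb_i,\ \delta W^k\}$. In each, $\varphi=1-c_0B_1\cdots B_d$, where c₀ is $\delta W^kc$ times a product of some of the $b_i$. Put φ₀ = φ and
$$c_i=-c_{i-1}(1-B_i),\qquad \varphi_i=1-c_iB_{i+1}\cdots B_d,\qquad f_i=(1-B_i)\varphi_{i-1}.$$
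By (2), we may successively replace $\log\varphi_{i-1}\,d\log B_i$ by $\log\varphi_i\,d\log f_i$. Each step changes the integrand by the derivative of a holomorphic form divisible by c₀, and such a form vanishes on the boundary of the cube. The result is $I(\varphi_d,f_1,\dots,f_d)$. ∎

**Lemma 3.** *There are a closed disc Δ = {|t| ≤ R₁} with R₁ ≥ 2, and constants δ₁ < 1/R₁ and C, depending only on d, with the following property. Suppose the $f_i$ are holomorphic with $|f_i-1|\le\delta_1$ on Δᵈ. Then I(f), taken with the principal logarithm, is a sum of at most C terms ±I(g) in which the $g_i$ are flat on D(50)ᵈ and satisfy $|\log g_i|\le1/2$ there. If the $f_i$ are rational over a field F, or algebraic, so are the $g_i$.*

*Proof.* We first reduce to tuples such that, on each face of the cube, some entry is identically 1. Treat the variables in turn. For the variable $t_j$ put
$$e_0f=1+(1-t_j)(f|_{t_j=0}-1),\qquad e_1f=1+t_j(f|_{t_j=1}-1),\qquad e_*f=\frac f{e_0f\cdot e_1f}.$$
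Factor each entry as $e_0f\cdot e_1f\cdot e_*f$ and expand. Every term has the desired property on both $t_j$-faces, except $(e_0f_i)_i$ and $(e_1f_i)_i$.

For the latter, put $h_i=f_i|_{t_j=1}$, write $e_1f_i=h_i\cdot(e_1f_i/h_i)$ for i ≥ 1, and expand again. The only bad term is $I(e_1f_0,h_1,\dots,h_d)$. It is zero because the $h_i$ do not involve $t_j$. The other exception is symmetric. These operations preserve the property on the faces already treated.

Next substitute $t_j\mapsto p(t_j)$, where p ∈ ℚ[t] is increasing on [0,1], $t^{d+2}\mid p$ and $(1-t)^{d+2}\mid 1-p$. This does not change I. Choose Δ to contain p(D(50)). The entries now have the form $1-a_i$ with
$$a_i=w_i^{d+2}a_i',\qquad w_0\cdots w_d=W,\qquad a_i'=O(\delta_1)\ \text{ on }D(50)^d,$$
where the $w_i$ are products of linear factors of W. If some $a_i$ vanishes identically, the term is zero.

Otherwise put $A_i=a_0\cdots a_i$, and apply (3) to $(A_{i-1},a_i)$ for i = 1,…,d. The integral becomes
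$$I\Big(1-A_d,\ \frac{A_0(1-a_1)}{1-A_0},\ \dots,\ \frac{A_{d-1}(1-a_d)}{1-A_{d-1}}\Big).$$
There are no boundary terms, because each primitive is a sum of holomorphic forms that contain, for every l, a factor $a_l$ or $da_l$.

Expand this into a bounded integer combination of terms $I(1-A_d,b_1,\dots,b_d)$. The $b_i$ are distinct members of the list consisting of the $w_l$ and $a'_l$ with l < d and the units $(1-a_l)/(1-A_{l-1})$. Scale them by fixed rational constants so that $|b_i|\le1$ on D(50)ᵈ. Since $A_d=W^{d+2}a_0'\cdots a_d'$, the quotient $A_d/(W^nb_1\cdots b_d)$ is holomorphic and O(δ₁) there. Apply Lemma 2 with k = 1, a fixed small rational δ, and δ₁ much smaller than δⁿ. ∎

Subdivide the cube finely and rescale the pieces. Each entry of a general I(f) then becomes an algebraic constant times a function close to 1 on Δᵈ. Constants matter only in the first entry, and any logarithm of an algebraic number is an integer multiple of an arbitrarily small one. Therefore:

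(4) *The spaces $\mathcal P_n$ and $\mathcal P^{\rm alg}$ are spanned by the numbers I(f) to which Lemma 3 applies.*

## 4. Models and a seminorm

A *k-model* is a pair of rational functions ξ(t), τ(t) with the properties below. Here G = {|ξ| = 1}, oriented by arg ξ.

- **(M1)** ξ(0) = ξ(1) = 1, and ξ′/wᵏ⁻¹ and τ/wᵏ are finite and nonzero on G.
- **(M2)** Outside the interior of D(2), including at ∞, we have 2 < |ξ| < ∞. Also ξ has no zero or pole in D(1/8).
- **(M3)** The quotient |τ|ᵈ/(|ξ|+|ξ|⁻¹) is bounded. On G, and outside the interior of D(2), we have |τ| < 1/10.
- **(M4)** G∖{0,1} is the union of two parts $G^+,G^-$ with |arg(±τ)| < π/(4d) on $G^\pm$. As chains, $\partial G^\pm=\pm k([1]-[0])$.

We use the following *straightening* observation. Suppose ξ and ξ′/wᵏ⁻¹ are holomorphic and nonzero on a compact set. Then, for t near that set and u small,
$$\xi(t)\big(1+w(t)^ku\big)=\xi\big(t+w(t)\,\sigma(t,u)\big),\tag{5}$$
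with σ holomorphic and σ(t,0) = 0. This is the implicit function theorem for the holomorphic function (ξ(t+wσ)/ξ(t)−1)/wᵏ, whose σ-derivative at 0 is ξ′/(ξwᵏ⁻¹).

**Lemma 4.** *For every k ≥ 1 there is a k-model over ℚ(i).*

*Proof.* Put z = t−1/2. The function
$$v=\frac{t(2t+3)}{(t-1)(5-2t)}$$
is a Möbius transform of z/(1+z²). It maps the disc |z| < 1 conformally onto the sphere minus [1/9, 9]. It sends t = 0, 1 to 0, ∞, and within the disc |v| = 1 only when Re z = 0.

Write X = (1+vᵏ)/(1−vᵏ) = A/B with A, B coprime polynomials. In the disc, the set |X| = 1 is the preimage of the 2k rays on which vᵏ is imaginary. Oriented by arg X, it consists of k arcs from 0 to 1 on which Im X > 0, and k arcs from 1 to 0 on which Im X < 0. On this set X′/wᵏ⁻¹ is finite and nonzero. Also X has no zero or pole in D(1/8).

Choose rationals ρ₁ < ρ < ρ₂ < 1 close to 1 and an integer Λ > 2, such that these arcs lie in |z| < ρ₁ and 1 < |X| < Λ on the annulus ρ₁ ≤ |z| ≤ ρ₂. For M large put
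$$\xi=\frac{A+\Lambda T}{B+T},\qquad T=w^k(z/\rho)^M .$$

- On |z| ≥ ρ₂, ξ is close to Λ.
- On |z| ≤ ρ₁, ξ is close to X in the spherical metric. By (5), the part G₁ of G in this disc has the structure just described.
- At points of G in the annulus, T/B = (X−ξ)/(ξ−Λ) and 1+T/B are bounded away from 0 and ∞. Differentiating shows that |ξ′| ≍ M there. So this part G₂ of G is a union of smooth closed curves.

Let τ₀ = (ξ−ξ⁻¹)/i near G₁, and τ₀ = −1 near G₂. This function satisfies the conditions on τ in (M1) and (M4). Every component of the complement of G contains a zero or pole of ξ. By Runge's theorem with interpolation, τ₀ can be approximated near G by a function τ ∈ ℚ(i)(t) that vanishes to order k at 0 and 1 and has poles only at zeros and poles of ξ.

Finally, multiply τ by a small positive rational and replace ξ by a large even power of itself. ∎

Fix one model for each k. For s = ±1, let $S^s$ be the sum of the 2ᵈ⁻¹ chains $G^{s_1}\times\dots\times G^{s_d}$ with $\prod s_j=s$. Its boundary lies in W = 0. Put
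$$c_k=\sum_{s=\pm1}\operatorname{Re}\frac1{(2\pi i)^d}\int_{S^s}\log\Big(1+s\prod_j\tau(t_j)\Big)\bigwedge_j d\log\xi(t_j).$$
Replacing the arcs by nearby polygons with vertices in ℚ(i) shows that $c_k\in\mathcal P_n$.

For real v define, with inf ∅ = ∞,
$$\|v\|_+=\inf\{\mu+a:\ \mu\in\mathcal M_n,\ a\in\mathbb Q_{\ge0},\ \mu\equiv v+ac_1 \bmod\mathcal L\},\qquad \|v\|=\|v\|_++\|-v\|_+ .$$
The first function is subadditive and homogeneous for positive rationals. So ‖·‖ is a ℚ-seminorm with values in [0,∞]. It vanishes on $\mathcal L$, and $\|-c_1\|_+\le1$.

**Lemma 5.** *If ‖c₁‖ = ‖v‖ = 0 and v > 0, then $v\in\mathcal M_n$.*

*Proof.* Since $\|-c_1\|_+<1$, some element of $\mathcal M_n$ is congruent mod $\mathcal L$ to a negative rational multiple of c₁. Hence some $\mu_0\in\mathcal M_n$ is congruent to −c₁. Choose μ ≡ v + ac₁ with μ and a so small that μ + aμ₀ < v. Then v − μ − aμ₀ is a positive element of $\mathcal L$, and Proposition 1 applies. ∎

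## 5. The main construction

### 5.1 The setting

Let F ⊂ ℂ be a Galois number field containing i. Call the identity and complex conjugation its *principal* embeddings. We work with a field E in one of two cases.

- **(R)** E = F(t₁,…,t_d), the function field of affine space.
- **(C)** d = 1, and E ⊃ F(t) is the function field of a smooth, projective, geometrically connected curve over F. We are given a disc in the complex curve on which t is a coordinate with image D(50). The points t = 0 and t = 1 of this disc, called the *marked points*, are F-rational.

Regard the variety as a variety over ℚ. Its complex points then have one component for each embedding of F.

In case (R) let r = 1/16. In case (C) let r ≤ 1/16 be so small that t identifies neighbourhoods of the two conjugate marked points with D(2r) in each nonprincipal component. Let Ω be the union of the sets D(20)ᵈ in the principal components and D(r)ᵈ in the others. Define Ω⁺ in the same way, with 40 and 2r.

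**The functions $\theta_j$.** We need $\theta_1,\dots,\theta_d\in E$ with two properties:

- $\Omega_\theta:=\{\max_j|\theta_j|\le2\}$ is contained in Ω;
- in the principal components, $|\theta_j|\le1/2$ when $t_j\in D(3)$.

In case (R) take $\theta_j=\lambda w(t_j)$, where λ ∈ F is close to 1/8 and its nonprincipal conjugates are large.

In case (C) we also require that θ = θ₁ vanish exactly at the marked points. In the identity component, let V be the part |t| < 4 of the given disc, and let U be the complement of the part |t| ≤ 3. For large ν₀ the line bundle of the divisor ν₀[0] has H¹ = 0. So the difference map
$$\mathcal O(U)\oplus t^{-\nu_0}\mathcal O(V)\to\mathcal O(U\cap V)$$
of Fréchet spaces is onto, hence open. Thus $(3/t)^\nu=h_U-h_V$, where $h_U\to0$ and $t^{\nu_0}h_V\to0$ as ν → ∞.

The functions $h_U$ and $(3/t)^\nu+h_V$ glue to a meromorphic function h₀ whose only pole is the marked point 0. It is large on D(3) ⊂ {|t| ≤ 2.4} and small outside D(20). Perturb it in its Riemann–Roch space so that it lies in E. Construct h₁ symmetrically at the marked point 1. Then take θ = λ/(h₀h₁), with λ ∈ F close to 1 and with large nonprincipal conjugates.

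**Sizes.** In case (R) let $\mathcal R=\mathcal O_F[t_1,\dots,t_d]$, which is finite over ℤ[t₁,…,t_d]. In case (C) let $\mathcal R$ be a ring finite over ℤ[θ] such that $\mathcal R\otimes\mathbb Q$ is the integral closure of ℚ[θ] in E.

Fix module generators of $\mathcal R$. An element has *size* at most h, for h ≥ 1, if it is a combination of the generators with polynomials of degree at most h whose coefficients have absolute values summing to at most eʰ. The following facts are immediate.

- **(S1)** size(ab) ≤ size(a) + size(b) + C.
- **(S2)** At most exp(Chⁿ) elements have size at most h.
- **(S3)** If size(a) ≤ h, then $|a|\le(2+\max_j|\theta_j|)^{Ch}$ everywhere.
- **(S4)** An element of E holomorphic on Ω is a quotient a/q with $a,q\in\mathcal R$ and q nowhere zero on $\Omega_\theta$.

For (S4), use lowest terms in case (R). In case (C), build q from the minimal polynomials of the values of θ at the poles.

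**The constant α₀.** Choose a ∈ F∩ℝ with |a| < 2 whose nonprincipal conjugates have modulus greater than 2. Let α₀ + α₀⁻¹ = a. An embedding of F(α₀) sends α₀ to the unit circle exactly when it is principal on F. We call such embeddings principal too. Properties (S1) and (S2) persist after adjoining to $\mathcal R$ an integral multiple of α₀.

Below, C denotes constants depending only on these data, and **not on k**. Constants $C_k$ may also depend on k.

### 5.2 Amplification

**Proposition 6.** *For each k there is δ > 0 with the following property. Let N be a positive integer and h ≥ N/δ. Let $f_0,\dots,f_d\in E$ be k-flat on Ω, with $|\log f_i|\le\delta N$ there. Suppose that*
$$f_i=1+W^ka_i/q,$$
*where $a_i,q\in\mathcal R$ have size at most h and $|q|\ge e^{-h}$ on $\Omega_\theta$. Then*
$$k^d\,\|I(f_0,\dots,f_d)\|\le Ch^n+CN^n\|-c_k\|_+ .$$

*Proof.* We choose δ last. So we may assume $C_kN\le h$ for every constant $C_k$ that occurs. Let M = ⌈C₀h⌉, with C₀ large and independent of k. Let α be a power of α₀ whose exponent is large in terms of k.

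**Step 1: the polynomials.** Let (ξ,τ) be the k-model.

In case (R), compose ξ and τ with t ↦ t/(t+γ(1−t)). Here γ ∈ F is very close to 1 and its nonprincipal conjugates are very small. In the principal components this preserves (M1)–(M4) and $c_k$. In the others it moves all zeros and poles of ξ close to 0. Hence, in every component,
$$|\xi(t_j)|^{\pm1}\le C_k\quad\text{and}\quad|\tau(t_j)|\le C_k\qquad\text{whenever }|\theta_j|>1/2.\tag{6}$$

For signs $s,\varepsilon_0,\dots,\varepsilon_d$, define elements of E(α₀) by
$$X_j=\xi(t_j)^Ng_j^{\varepsilon_j},\qquad x_j=(\alpha^NX_j)^{\varepsilon_j}\qquad(1\le j\le d),$$
$$y=\Big(1+s\prod_j\tau(t_j)\Big)^N f_0^{\varepsilon_0}\,g_1^{\varepsilon_1}\cdots g_d^{\varepsilon_d}\ \psi\,\Psi .$$
Here
$$\psi=1+2^{-\lceil h\rceil}W^k\sum_\nu n_\nu\gamma_\nu,$$
where the $\gamma_\nu\in\mathcal R$ are fixed field generators of E, including 1. The $n_\nu$ are integers bounded by a fixed power of h, chosen in Step 4. The functions $g_j$ and Ψ depend on the case.

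*In case (R)* put $\chi_j=1+W^k\theta_j^M/q$ and $g_j=\chi_j/f_j$, and put
$$\Psi=\Big(1-\beta_+\prod_j(1-X_j)\Big)^{d+2}\Big(1-\beta_-\prod_j(1-X_j^{-1})\Big)^{d+2}.$$
Choose $\beta_\pm\in F(\alpha_0)$ so that the pair $(\beta_+,\beta_-)$ is within $e^{-h}$ of (0,0), (1,0) or (0,1) in the embeddings where |α| = 1, |α| > 1 or |α| < 1, respectively. Rounding in the lattice of integers gives such numbers with numerators and denominators of size at most Ch.

*In case (C)* put g₁ = f₁. Write the functions y/Ψ, for all signs, as quotients a′/q′ of elements of $\mathcal R$ of size at most Ch. By (S4) and the hypotheses, we can take a common q′, independent of the $n_\nu$, with $|q'|\ge e^{-Ch}$ on a fixed neighbourhood of G in the principal discs. Put $\Psi=q'/(q'+\theta^M)$.

Step 3 shows that x = (x₁,…,x_d) is generically finite. Let P be the primitive integer polynomial in n variables proportional to the characteristic polynomial of y for E(α₀)/ℚ(x). Let Q(x) be its leading coefficient in y. Jensen's formula gives
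$$m(P)=m(Q)+\int_{\mathbb T^d}\ \sum_{p\,\mapsto\,x}\log^+|y(p)|,\tag{7}$$
with normalized Haar measure. The points p range over the components for all embeddings of F(α₀). We may ignore any proper algebraic subset of them.

**Step 2: $m(Q)\in\mathcal L$, and only the principal sets D(3)ᵈ contribute to the integral in (7).**

*Case (C).* Here Q has one variable, so $m(Q)\in\mathcal L$. Outside $\Omega_\theta$ we have $|y|=|a'/(q'+\theta^M)|<1$ by (S3). On $\Omega_\theta$ we have $|x_1|=|\alpha\xi|^{\pm N}|f_1|$. By (M2) and the choice of α, this is different from 1 outside the principal sets D(3).

*Case (R).* We claim that at every point with $|x_1|,\dots,|x_d|\le1$,
$$|f_i|^{\pm1}\le e^{\delta N},\qquad|\psi|\le e^{\delta},\qquad |g_l|^{\pm1}\le e^{2\delta N}\ \text{ whenever }|\theta_l|\le1/2.\tag{8}$$
On $\Omega_\theta$ this follows from the hypotheses and the choice of M.

Elsewhere, let $T=|\theta_j|>2$ be the largest of the $|\theta_l|$. By (6), $|g_j|\le C_k^N\le e^h$. Write
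$$g_j=\frac{1+z}{1+\rho z},\qquad z=W^k\theta_j^M/q,\qquad\rho=a_j/\theta_j^M .$$
By (S3), $|\rho|\le e^{-h}/2$. Hence $|z|\le4e^h$, that is, $|W^k/q|\le4e^hT^{-M}$. Using (S3) again, all $|f_i-1|$ and $|\psi-1|$ are at most $e^{-h}$. So is $|\chi_l-1|$ when $|\theta_l|\le1/2$. This proves (8).

At such a point, consider an index l. If $|\theta_l|>1/2$, then (6) applies. Otherwise (8) bounds $|\xi(t_l)|^{\pm1}$ by a constant times $|x_l|^{-1}$, and then (M3) bounds $\tau(t_l)$. Moreover Ψ is a Laurent polynomial in x, and $g_l^{\varepsilon_l}=X_l\,\xi(t_l)^{-N}$.

So y times a suitable monomial in x is bounded over the unit polydisc. The same holds for the elementary symmetric functions of its conjugates over ℚ(x). Hence Q is a monomial times an integer polynomial Q₁ without zeros in the open polydisc. Thus $m(Q)=\log|Q_1(0)|\in\mathcal L$.

Now suppose that all $|x_j|=1$. In a principal component we have $|g_l^{\varepsilon_l}|=|\xi(t_l)|^{-N}$. If $t_l\in D(3)$, then $|\log|\xi(t_l)||\le2\delta$ by (8), so $|\tau(t_l)|<1/5$. If $t_l\notin D(3)$, then $|\xi(t_l)|>2$ and $|\tau(t_l)|<1/10$. So outside D(3)ᵈ,
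$$|y|\le(6/5)^N\,2^{-N}e^{C\delta N}<1 .$$

In a nonprincipal component put $A=\max(|\alpha|,|\alpha|^{-1})^N$. All $X_l$ have modulus $|\alpha|^{-N}$. By (6), (8) and (M3), for each l,
$$|g_l^{\varepsilon_l}|\le C_k^NA,\qquad|\tau(t_l)|^{dN}\le C_k^NA,$$
with $C_k$ independent of α. Thus $|y/\Psi|\le C_k^NA^{d+1}$. The choice of $\beta_\pm$, together with $A^d\le e^h$, gives $|\Psi|\le CA^{-d-2}$. Hence |y| < 1 if α is a high enough power of α₀.

**Step 3: the principal contribution.** Work in a principal set D(3)ᵈ. Put u₀ = log f₀ and $u_j=\log g_j$. By the maximum principle on D(20)ᵈ and the choice of M, we have $|u_i|\le2\delta N|W|^k$.

The set $|x_1|=\dots=|x_d|=1$ therefore lies close to Gᵈ. By (5), on a fixed neighbourhood of Gᵈ,
$$X_j=\xi(\Theta_j(t))^N,\qquad\Theta_j(t)=t_j+w(t_j)\,O_k(\delta),$$
with Θ holomorphic. For small δ, the map Θ is biholomorphic near Gᵈ and preserves each hyperplane $t_j=0$ and $t_j=1$. The set in question is Θ⁻¹(Gᵈ).

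On this set, (M1) gives $\tau(t_j)=\tau(\Theta_j)(1+O_k(\delta))$. So $\prod_j\tau(t_j)$ has argument within π/3 of 0 or π, and modulus between $|W|^k/C_k$ and 1/5. The first factor of y thus contributes to log|y| a term of absolute value at least $N|W|^k/C_k$, with the sign of $s\operatorname{Re}\prod_j\tau(t_j)$. The other factors contribute $O_k(\delta N|W|^k)$. Hence, away from W = 0, we have |y| > 1 exactly on $\Theta^{-1}(S^s)$.

In case (R), Ψ is a Laurent polynomial in the $X_j=\xi(\Theta_j)^N$. Its contribution to (7) is therefore independent of the $\varepsilon_i$. Summed over s, it is an integer multiple of
$$m(\Psi)=(d+2)\log|(1-\beta_+)(1-\beta_-)|\in\mathcal L,$$
and we discard it.

Put φ = ψ in case (R) and φ = ψΨ in case (C). Put $\omega_j=N\,d\log\xi(t_j)$ and
$$H^s=N\log\Big(1+s\prod_j\tau(t_j)\Big)+\log\varphi .$$
The remaining contribution is the real part of $(2\pi i)^{-d}$ times the integral over $\Theta^{-1}(S^s)$ of
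$$\Big(H^s+\sum_{i=0}^d\varepsilon_iu_i\Big)\bigwedge_{j=1}^d(\omega_j+\varepsilon_j\,du_j).\tag{9}$$
This is a holomorphic d-form near Gᵈ, so it is closed and restricts to zero on hyperplanes. The linear homotopy from Θ⁻¹ to the identity keeps the boundary of the chain in W = 0. We may therefore integrate over $S^s$ instead.

Fix κ = ±1, and average (9) over the signs with $\varepsilon_0\cdots\varepsilon_d=\kappa s$. The average is
$$H^s\bigwedge_j\omega_j\ +\ \kappa s\,u_0\bigwedge_jdu_j\ +\ \sum_ju_j\,\omega_1\wedge\dots\wedge du_j\wedge\dots\wedge\omega_d .$$
We integrate over $S^s$ and sum over s.

- The last sum is exact, with a primitive vanishing on W = 0. It contributes 0.
- The middle form is holomorphic on all of D(3)ᵈ. So in each variable $G^\pm$ may be replaced by ±k[0,1]. It contributes $\kappa(2k)^dI(f_0,g_1,\dots,g_d)$.
- The first form contributes $N^nc_k$ plus $\operatorname{Re}\,(2\pi i)^{-d}\int_{G^d}\log\varphi\bigwedge_j\omega_j$.

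The last integral lies in $\mathcal L$, because G bounds {|ξ| < 1} ⊂ D(2). In case (R), Cauchy's formula expresses it through log|ψ| at d-tuples of zeros of ξ. In case (C), it is a sum of residues of η(φ,ξ), which are logarithms of absolute values of algebraic tame symbols.

All principal embeddings give the same result mod $\mathcal L$. So for each κ there is a positive rational combination $\mu_\kappa$ of the numbers m(P), with total weight at most 2, such that
$$\mu_\kappa\equiv\kappa(2k)^d\,I(f_0,g_1,\dots,g_d)+N^nc_k\pmod{\mathcal L}.\tag{10}$$

**Step 4: m(P) ≤ Chⁿ.** Since $C_kN\le h$, the functions $x_j$ and y are quotients of elements of size at most Ch, with a common denominator B. By Bézout's theorem, $[E(\alpha_0):\mathbb Q(x)]\le Ch^d$.

The function y depends affinely on the $n_\nu$, and the ratios of the coefficients include all $\gamma_\nu$. So two embeddings of E(α₀) over ℚ(x) that differ on E agree on y only for $(n_\nu)$ in a proper affine subspace. There are at most $Ch^{2d}$ such subspaces, counting all choices of signs. Choose the $n_\nu$ to avoid them. Then E ⊂ ℚ(x,y). Hence P is, up to sign, the first or second power of a primitive irreducible polynomial P₀.

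Let L be a positive integer. Consider the integer polynomials Φ in n variables with partial degrees less than L and coefficients in $[0,e^{hL}]$. There are at least $\exp(hL^{n+1})$ of them. The elements $B^{nL}\Phi(x,y)$ have size at most ChL. By (S2) they take at most $\exp(C(hL)^n)$ values.

For L a large enough constant times hᵈ, two of these values coincide. The difference of the two polynomials is a nonzero multiple of P₀ in ℤ[x,y]. Therefore
$$m(P_0)\le hL+n\log L\le Ch^n .$$

Thus $\mu_\kappa\le Ch^n$, and (10), for both values of κ, gives the asserted bound for $I(f_0,g_1,\dots,g_d)$. This finishes case (C).

In case (R), the same argument applies, with the same $\chi_j$, when any of $f_1,\dots,f_d$ are replaced by 1. Writing $f_j=\chi_j/g_j$ and expanding gives the bound for I(f). ∎

## 6. Continuity

In case (R), the nonprincipal components impose no real restriction.

**Lemma 7.** *Let $g_i\in F(t_1,\dots,t_d)$ be flat on D(50)ᵈ, with $|\log g_i|\le1/2$ there. Then $I(g)=I(\tilde g)$ for some $\tilde g_i\in F(t_1,\dots,t_d)$ that are flat on Ω⁺ and satisfy $|\log\tilde g_i|\le1$ there.*

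*Proof.* Every conjugate of $g_i$ is regular and equal to 1 at the vertices of the cube. By Runge's theorem and weak approximation, there is p ∈ t + wF[t] with two properties. It is arbitrarily close to t on the principal sets D(40). Its nonprincipal conjugates are arbitrarily close to 0 and 1 on the respective components of D(2r). Take $\tilde g_i=g_i(p(t_1),\dots,p(t_d))$. Cauchy's theorem shows that I is unchanged. ∎

By (S4), Proposition 6 applies to $\tilde g$ with k = 1 and with N and h large. Hence ‖I(g)‖ < ∞. By Lemma 3 and (4), the seminorm is finite on $\mathcal P_n$. In particular,
$$\|c_k\|<\infty\quad\text{for every }k.\tag{11}$$

The point of the next bound is that it involves neither the degrees nor the heights of the functions.

**Proposition 8.** *In either case (R) or (C), let $g_0,\dots,g_d\in E$ be flat on Ω⁺, with $|\log g_i|\le1$ there. Then*
$$\|I(g_0,\dots,g_d)\|\le C\prod_i\ \sup_{\Omega^+}|\log g_i| .$$

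*Proof.* After replacing the $g_i$ by powers, it suffices to prove ‖I(g)‖ ≤ C. Fix k, put K = kn, and let ν be an integer that is large in terms of g and k.

*Approximation.* Put
$$J_i=\sum_{j<K}\binom\nu j(g_i-1)^j,\qquad H_i=\frac{g_i^\nu-J_i}{W^K}.$$
Then $H_i$ is holomorphic on Ω⁺, and $|H_i|\le e^{2\nu}$ by the maximum principle.

In each component, decompose $H_i$ under the symmetries $t_j\mapsto1-t_j$. This writes it as a combination of the squarefree monomials in the $2t_j-1$, with coefficients that are power series in the $w(t_j)$ bounded by $Ce^{2\nu}$. Truncate these series at degree Cν. Then round the coefficients, in all embeddings at once, to $2^{-\lceil C'\nu\rceil}\mathcal O_F$ for a large constant C′.

We obtain $p_i\in F[t_1,\dots,t_d]$ with $|p_i-H_i|\le e^{-(10n+1)\nu}$ on Ω. Its degree is at most Cν. Its common denominator and the conjugates of its coefficients are at most $e^{C\nu}$. Here C does not depend on g or k. Put $G_i=J_i+W^Kp_i$. Then
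$$\varphi_i:=G_i/g_i^\nu=1+W^K\rho_i,\qquad|\rho_i|\le e^{-10n\nu}\ \text{ on }\Omega .$$

*The main term.* The $G_i$ are flat on Ω, with $|\log G_i|\le2\nu$. We have
$$(G_i-1)/W=(J_i-1)/W+W^{K-1}p_i .$$
The first summand has a fixed denominator as in (S4), and a numerator of size $O_{g,k}(\log\nu)$. So, for large ν, Proposition 6 applies to the $G_i$ with the 1-model and with N, h ≤ Cν. It gives
$$\|I(G_0,\dots,G_d)\|\le C\nu^n,\tag{12}$$
with C independent of g and k.

*The error term.* Since I is multiplicative and alternating, $I(G)-\nu^nI(g)$ is a sum of n terms $\pm I(\varphi_i,b_1,\dots,b_d)$. Each $b_j$ has the form $9^{-\nu}G_l$ or $9^{-\nu}g_l^\nu$; the constant factor does not affect $d\log b_j$. On Ω we have $e^{-5\nu}\le|b_j|\le1$. Hence
$$c=-2^{n\nu}\rho_i/(b_1\cdots b_d)$$
is bounded by 1 on Ω.

Lemma 2, with $\delta=2^{-\nu}$, writes each term as a sum of 2ᵈ numbers ±I(f). Their entries are k-flat on Ω, with logarithms $O_k(2^{-\nu})$.

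The function $H_i$ is $((g_i-1)/W)^K$ times an integer polynomial in $g_i$ of degree at most ν with coefficients at most $4^\nu$. Apply (S4) to $g_l^{\pm1}$, $(g_l-1)/W$ and the $t_j$, and use $|G_l|\ge e^{-2\nu}$. It follows that the entries satisfy the size and denominator hypotheses of Proposition 6 with $h=C_g\nu$. For large ν, the constant $C_g$ depends on g but not on k. Proposition 6 with N = 1 gives
$$\|I(G)-\nu^nI(g)\|\le k^{-d}\big(C_g'\nu^n+C\|c_k\|\big),$$
where $C'_g$ is again independent of k.

Combine this with (12), divide by νⁿ, and let ν → ∞, using (11). We obtain $\|I(g)\|\le C+C'_gk^{-d}$. Now let k → ∞. ∎

## 7. The seminorm vanishes

**Proposition 9.** *The seminorm vanishes on $\mathcal P_n$. For n = 2 it vanishes on $\mathcal P^{\rm alg}$.*

*Proof.* Let $\mathcal B$ be the Hausdorff completion of $(\mathcal P_n,\|\cdot\|)$. It is a real Banach space. Fix F. Let $\mathcal G$ be the additive group of holomorphic functions u on Δⁿ with $e^u\in F(t_1,\dots,t_n)$. It is dense in the polydisc algebra $\mathcal A$ of Δⁿ. For $u_i\in\mathcal G$ put
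$$J(u_1,\dots,u_n)=\operatorname{Re}\frac1{(2\pi i)^d}\int_{[0,1]^n}du_1\wedge\dots\wedge du_n .$$

By Stokes' theorem, J(u) is a signed sum of 2n integrals I over the faces. By Lemma 3, Lemma 7 and Proposition 8, ‖J(u)‖ is bounded when all $u_i$ are small. A multi-additive map on a dense subgroup that is bounded near 0 extends to a bounded real-multilinear map. So J induces such a map $\mathbf J:\mathcal A^n\to\mathcal B$. It is alternating, vanishes when an entry is constant, and is additive under subdivision of the cube.

Let z be a linear form with coefficients in ℚ(i). Both z and iz are limits of elements of $\mathcal G$ that are functions of z alone. Hence $\mathbf J(z,iz,\dots)=0$. Polarization and continuity give
$$\mathbf J(z,iz',\dots)=\mathbf J(iz,z',\dots)$$
for all linear forms z and z′. So on linear forms $\mathbf J$ factors through the complex exterior power. That is, $\mathbf J=b\circ\det$ for a real-linear map $b:\mathbb C\to\mathcal B$.

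Now take any $u_i\in\mathcal G$ and divide the cube into Lⁿ equal cubes. After rescaling, $u_i$ becomes on each of them a constant, plus L⁻¹ times its differential at a corner, plus O(L⁻²), uniformly on Δⁿ. Summing and letting L → ∞ gives
$$\mathbf J(u)=b\Big(\int_{[0,1]^n}du_1\wedge\dots\wedge du_n\Big).$$

Choose $u_j=u_j(t_j)\in\mathcal G$ with $u_j(1)-u_j(0)=2\pi i$ for j ≥ 2, and with u₁(1)−u₁(0) equal to log 2 or to 2πi. Such functions come from polynomial approximations to $e^{2\pi it}$ and $2^t$ with the exact values at 0 and 1. Then J(u) is log 2 or 0, so $\mathbf J(u)=0$. Thus b kills $(2\pi i)^d\log2$ and $(2\pi i)^n$. These span ℂ over ℝ, so b = 0 and $\mathbf J=0$.

If the $f_i\in F(t_1,\dots,t_d)$ are as in Lemma 3, then
$$I(f)=\pm J\big(\log(1+t_n(f_0-1)),\ \log f_1,\dots,\log f_d\big).$$
As F was arbitrary, (4) proves the first assertion.

For the second, by (4) and Lemma 3 it suffices to treat algebraic g₀, g₁ that are flat on D(50) with $|\log g_i|\le1/2$. Choose F to contain their Taylor coefficients at 0 and 1. Then E = F(t,g₀,g₁) is as in case (C). For small r, the $g_i$ are flat with $|\log g_i|\le1/2$ on all of Ω⁺.

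By Runge's theorem and weak approximation, each $g_i$ is a uniform limit on Ω⁺ of polynomials $g_i'\in1+wF[t]$. Proposition 8 gives ‖I(g)−I(g′)‖ → 0, and ‖I(g′)‖ = 0 by the first assertion. ∎

## 8. Proofs of the main results

**Theorem B** follows from Proposition 9 and Lemma 5, since $c_1\in\mathcal P_n$. ∎

**Proof of Theorem A.** For a root of unity z put
$$\ell(z)=\operatorname{Re}\big((2\pi i)^{-d}\operatorname{Li}_n(z)\big).$$
Let γ be the polygonal path 1 → i/2 → −1. For z ≠ ±1, the function $1-zx_1\cdots x_d$ has positive real part on γᵈ. Termwise integration gives
$$\int_{\gamma^d}\log(1-zx_1\cdots x_d)\bigwedge_j\frac{dx_j}{x_j}=-(-2)^d\big(\operatorname{Li}_n(z)-2^{-n}\operatorname{Li}_n(z^2)\big).$$
The left side is a sum of 2ᵈ integrals over cubes. Hence
$$\ell(z)\equiv2^{-n}\ell(z^2)\pmod{\mathcal P_n}.\tag{13}$$

Add the relations (13) for the two primitive cube roots of unity ω and ω². Since $\ell(\omega)+\ell(\omega^2)=(3^{1-n}-1)\ell(1)$, we get $\ell(1)\in\mathcal P_n$. Then also $\ell(-1)=(2^{1-n}-1)\ell(1)\in\mathcal P_n$. So (13) holds for every root of unity. The sequence z, z², z⁴, … is eventually periodic, so $\ell(z)\in\mathcal P_n$ for all of them.

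If χ has conductor f, the functional equation gives
$$L'(\chi,1-n)=\frac{(n-1)!}{2}\Big(\frac f{2\pi i}\Big)^{n-1}\sum_{a=1}^f\chi(a)\operatorname{Li}_n(e^{2\pi ia/f})\ne0 .$$
As χ is real, taking real parts shows that this number lies in $\mathcal P_n$. By Theorem B its absolute value lies in $\mathcal M_n$. Raising the polynomial to a power makes r an integer. ∎

**Proof of Theorem C.** Proposition 9 and Lemma 5 show that the nonnegative elements of $\mathcal P^{\rm alg}$ lie in $\mathcal M_2$.

Conversely, let 0 ≠ P ∈ ℤ[x,y]. The substitution $x\mapsto xy^N$ preserves m(P), and for large N it makes the leading coefficient in y a constant times a power of x. We may then assume that P is irreducible and involves y. Modulo $\mathcal L$, Jensen's formula gives
$$m(P)\equiv\operatorname{Re}\frac1{2\pi i}\int\log y\ d\log x .$$
The integral is over the closure of {|x| = 1, |y| > 1} in the normalization of the curve P = 0, with any local branches of log y.

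This set is a compact semialgebraic chain defined over the real algebraic numbers, and x and y are finite and nonzero on it. Cut it at algebraic points into short arcs. Deform each arc to a straight segment in an algebraic local coordinate. Each piece is then a generator of $\mathcal P^{\rm alg}$. ∎

**Proof of Corollary D.** Part 1 holds because $\mathcal P^{\rm alg}$ is a vector space.

Let f and g be functions on a curve over $\overline{\mathbb Q}$. Let γ be a path with algebraic endpoints that avoids their zeros and poles. Locally,
$$\eta(f,g)=\operatorname{Im}(\log f\ d\log g)-d(\arg f\cdot\log|g|).$$
For nonzero algebraic a and b we have $\frac1{2\pi}\arg a\,\log|b|=I(a,\,1+(|b|-1)t)$. Subdividing γ as above therefore shows that
$$\frac1{2\pi}\int_\gamma\eta(f,g)\in\mathcal P^{\rm alg}.$$

For part 2 we use Beilinson's theorem [B, SS] together with modularity [BCDT]. They give functions $f_j,g_j\in\mathbb Q(A)^\times$ and a closed path γ such that $\frac1{2\pi}\sum_j\int_\gamma\eta(f_j,g_j)$ is a nonzero rational multiple of L′(A,0).

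For part 3, the Bloch–Wigner dilogarithm $\mathcal D$ satisfies $d\mathcal D=\eta(z,1-z)$ and $\mathcal D(1/2)=0$. So $\mathcal D(z)/\pi\in\mathcal P^{\rm alg}$ for algebraic z. By [NY], Vol(Y) is a rational combination of values of $\mathcal D$ at algebraic numbers.

In both cases Theorem C applies to the absolute value of the number in question. ∎
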